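# Priced Forests and Small Balls: Exact Non-bipartite Matching in $n^{2/3+o(1)}$ Semi-Streaming Passes

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a randomized semi-streaming algorithm that finds an exact maximum cardinality matching of an arbitrary graph in $n^{2/3+o(1)}$ passes and $\tilde O(n)$ space. This equals the best published bound for bipartite graphs. For non-bipartite graphs we know of no published bound of the form $n^{1-\Omega(1)}$.

There are two main ingredients. The first lets Edmonds' blossom search label about $n^{1/3}$ new vertices per pass. The second is a system of prices that shares one search forest among many augmentations. Together they reduce the problem to $\tilde O(n^{1/3})$ directed shortest path computations and $\tilde O(n^{2/3})$ further passes.

## 1 Introduction

Let $G=(V,E)$ be a simple graph on $n$ vertices whose edges arrive as a stream in arbitrary order. With $\tilde O(n)$ space, can we find a maximum matching in as few passes as we can when $G$ is bipartite? Ahn and Guha [1] studied the approximate version of this question, and showed that the odd set constraints can be handled in $\mathrm{poly}(1/\epsilon,\log n)$ passes and polynomial time. A $(1-\epsilon)$-approximation is now possible in $O(\log n/\epsilon)$ passes [2, 3] or, improving on [10], in $O(1/\epsilon^2)$ passes [6, 19]. These bounds are at least linear at $\epsilon=1/n$, which is the accuracy an exact answer requires.

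For bipartite graphs, Assadi, Jambulapati, Jin, Sidford and Tian [4] found an exact maximum matching in $n^{3/4+o(1)}$ passes. They compute an approximate matching and then find each remaining augmenting path by directed reachability. The reachability algorithm of Hoppenworth, Li, Mahabadi and Tarnawski [13] improves this to $n^{2/3+o(1)}$. A lower bound of $\Omega(\log n/\log\log n)$ appears in [12]. The bipartite approach breaks down in general graphs because alternating reachability is not transitive, so shortcuts cannot be concatenated.

**Our Results:** We close the gap between the two upper bounds.

**Theorem 1.** *There is a randomized algorithm that, with high probability, finds a maximum cardinality matching of any $n$-vertex graph in $n^{2/3+o(1)}$ passes and $\tilde O(n)$ space.*

More precisely, if directed shortest paths take $R$ passes, then we use $\tilde O(n^{2/3}+n^{1/3}R)$ passes. We do not treat weighted matching.

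**Our Techniques:** The first idea is that a slow blossom search constrains the graph it explores. If the search labels few vertices, then its inner vertices have small balls in the alternating distance. Once those balls are removed, the vertices inside its blossoms have small balls too. Two sweeps of ball carving therefore cover the search by small blocks, in which edges can be fetched ahead of time. The carving follows Cohen [8], and the fetching adapts the skeletons of [13] to blossoms.

Restarting this search after every augmentation would be too slow, so we keep the forest and discard only the part that an augmentation makes unreachable. The representation by rows and bins, and the idea of limiting growth so that little is discarded, come from OpenAI's sequential algorithm [16]. We replace its flow ledgers by exponential prices, as in online routing [5], since prices need only shortest paths.

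While many augmentations remain, we combine the prices with edge reweighting as in [1, 3]. Balancing violated edges against overcovered edges in that step is related to the method of Li, Li and Zhang [14].

**Roadmap:** Section 2 reviews the blossom search and two known tools. Section 3 gives the overall algorithm and the prices. Section 4 handles the case in which many augmentations remain. Section 5 develops two search procedures, and Section 6 uses them for the last $O(n^{1/3})$ augmentations.

## 2 Preliminaries

Throughout, $\nu$ is the maximum matching size, $M$ is the current matching, and a *pair* is an edge of $M$. We write
$$\lambda=\lceil\log_2 n\rceil+1,\qquad L=\lceil n^{1/3}\rceil,\qquad \beta=L^2 .$$
There are polynomially many high probability events, and we assume that they all occur.

### 2.1 Search Forests

A *search forest* [9] labels all exposed vertices, and both or neither of the ends of each pair. A labeled vertex is *inner* or *outer*. The outer vertices are partitioned into *blossoms*, which may be singletons. Exactly one vertex of a blossom is not matched inside it. That vertex is either exposed, making the blossom a root, or matched to an inner vertex called the *stem* of the blossom. Each inner vertex hangs from a parent blossom by a non-matching edge.

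An edge is *violated* if it joins an outer vertex to an unlabeled vertex, or to an outer vertex of another blossom. A *step* on a violated edge does one of three things:

- It labels a new pair, with one end inner and the other outer.
- It shrinks the tree paths from the two ends to their lowest common ancestor into one blossom.
- It reports an augmenting path, if the ends lie in different trees.

To *process* a set of edges is to take steps on them until none is violated. A forest is *closed* in a graph if no edge of that graph is violated. We use the following standard facts [9, 15].

- **(S1)** Outer vertices stay outer, and blossoms only merge. Every stem on the path from a vertex to its root was labeled no later than that vertex.
- **(S2)** The number of steps is linear in the number of labeled vertices. We store the edges they use. Together with $M$, these edges make every blossom factor-critical, and contain an even alternating path from an exposed vertex to every outer vertex.
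- **(S3)** (Gallai–Edmonds.) If the forest is closed, then $M$ is maximum. The outer vertices are those missed by some maximum matching, the blossoms are the components they induce, and the inner vertices are their other neighbors.

A *gap* of an alternating path is a maximal unlabeled subpath.

**Lemma 2.** *Let $P$ be an alternating path with no violated edge. Suppose that $P$ starts at an inner vertex along its pair, or starts in a blossom and avoids the pair joining that blossom to its stem. Then all of $P$ is labeled. Moreover, every alternating path has a violated edge between any two consecutive gaps.*

*Proof.* From an inner vertex, $P$ follows the pair into a blossom. No other pair leaves that blossom, so $P$ can leave it only by a non-matching edge. That edge is not violated, so it leads to an inner vertex, and the argument repeats. It applies equally to a start in a blossom.

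For the last claim, an unviolated edge out of a gap ends at an inner vertex. By the first claim, the path cannot reach the next gap without a violated edge. □

A *plain pass* stores one edge from each unlabeled vertex to an outer vertex, if there is one. It also stores a spanning forest of the edges between distinct blossoms. It then processes these edges.

**Lemma 3.** *After a plain pass, the number of violated edges on an alternating path is at most the number of its vertices that became outer in that pass.*

*Proof.* Every unlabeled neighbor of an old outer vertex is now labeled, and adjacent old blossoms have merged. So each violated edge has an end that has just become outer. Violated edges are non-matching edges, and those of an alternating path are disjoint. □

A *round* is any sequence of steps. It is *thorough* if both ends of every edge violated at its end were inner at its start.

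**Lemma 4.** *After $\lambda$ consecutive thorough rounds that find no augmenting path, the forest is closed.*

*Proof.* Call a blossom *active* after a round if it contains a vertex that was inner at the start of that round. Every violated edge then joins two active blossoms. During the next round, call a blossom *marked* if it contains both ends of such an edge. Call a vertex *fresh* if it is labeled in that round.

We claim that each vertex becoming outer in that round lies in a marked blossom, or in an all-fresh blossom whose nearest ancestor blossom that is not all-fresh is marked. A step on an initially violated edge creates a marked blossom. Any other step uses an edge with an end $x$ that became outer in this round. Labeling a pair below $x$ preserves the claim. A shrinking step either includes the marked blossom at or above $x$, or takes place below an all-fresh blossom, where every vertex is fresh. This proves the claim.

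Hence every active blossom is marked, and contains two blossoms that were active after the previous round. The number of active blossoms therefore halves in each round. After $\lambda$ rounds at most one is left, so no edge is violated. □

### 2.2 Shortest Paths and Sparsification

**Theorem 5.** [13] *Exact single-source distances in a digraph with nonnegative, polynomially bounded integer lengths can be computed with high probability in $\tilde O(n)$ space and $R=n^{1/3+o(1)}$ passes.*

We apply this to digraphs with $\tilde O(n)$ nodes, $\tilde O(n)$ stored arcs, and a few arcs generated by each stream edge. When a node represents a set of vertices, we attach the stream arcs to copies of the individual vertices and join these copies to the node by stored arcs. This avoids parallel arcs. After scaling up and adding one to all lengths, one further pass recovers a shortest path tree.

**Theorem 6.** [7] *A graph with polynomially bounded integer weights has a reweighted subgraph with $\tilde O(n/\eta^2)$ edges, the same weighted degrees, and every cut preserved within a factor $1\pm\eta$. It can be found with high probability in polynomial time and space nearly linear in the input.*

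By the usual merge-and-reduce scheme, such a subgraph with $\eta=1/2$ can be built in one pass and $\tilde O(n)$ space.

## 3 The Maximum Matching Problem

The algorithm EXACTMATCH is as follows.

1. Start with $M=\emptyset$, and let $K$ run through the powers of two from $2^{\lambda-1}$ down to $1$. Set
$$b=\lceil 30n/K\rceil,\qquad \gamma=\left\lceil \frac{n}{22\,b\ln(n+1)}\right\rceil=\Omega(K/\log n).$$
2. For each $K$, run a sequence of *phases*. A phase *succeeds*, and stops, as soon as it has made $\gamma$ augmentations. It *fails* if it exhausts its budget of passes first.
3. After the first failure, move to the next value of $K$.

We implement a phase in two ways.

**Theorem 7.** *For $K>n^{1/3}$ there is a phase with $O(n\log n/K)$ passes and $\tilde O(n)$ space such that, with high probability, failure implies $\nu-|M|<K$.*

**Theorem 8.** *For $K\le n^{1/3}$ the same guarantee holds with $\tilde O(n^{2/3}+n^{1/3}R)$ passes.*

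**Roadmap:** Sections 3.1 and 3.2 describe the state and the prices shared by both implementations. Section 3.3 deduces Theorem 1.

### 3.1 The State of a Phase

A phase maintains a vertex set $Z$ and a subgraph $\Gamma$ of $G[Z]$. The set $Z$ consists of all exposed vertices and some pairs, and these pairs belong to $\Gamma$. We require that a closed forest of $\Gamma$ labels all of $Z$. We call its blossoms *bins* and its inner vertices *rows*. The number $\mathrm{ex}$ of exposed vertices equals the number of bins minus the number of rows.

Initially $Z$ is the set of exposed vertices and $\Gamma$ has no edges. There are three operations.

- **Extension.** Add edges to $\Gamma$, possibly with one new pair $ad$ in which $a$ is joined to an outer vertex. This is allowed if no augmenting path appears.
- **Gain.** Suppose that adding one edge, or one pair with its edges, would create an augmenting path. Outside the new part, this path consists of two even alternating paths of $\Gamma$. Augment $M$ along it. Keep the bins reachable by alternating paths of $\Gamma$ from the remaining exposed vertices, and the rows adjacent to these bins. All other vertices of $Z$ *die* and leave $Z$.
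- **Pruning.** Delete edges of $\Gamma$, subject to the restrictions given in Section 3.2.

A vertex that dies may enter $Z$ again, and we treat each of its lives as a different vertex. When a pair $ad$ enters, we call $d$ a *head* and $a$ its *gate*. These names do not change when $M$ changes. The initial vertices are heads with *virtual* gates, which never die. An *entrance* of a bin is a virtual gate or a row whose head lies in that bin.

**Lemma 9.** *The operations preserve the requirements on the state, and the following hold.*

*(a) Bins only merge or die as a whole. Counting a new pair as one bin and one row, a merge joins $j$ bins and $j-1$ rows.*

*(b) A neighbor in $\Gamma$ of an outer vertex $x$ does not die before $x$, provided their edge is not pruned while it joins a row to a bin.*

*(c) Every bin has an entrance.*

*(d) After $g$ gains, exactly $2g$ dead heads have a gate that is not dead.*

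*Proof.* In an extension, outer vertices stay outer, the new head is outer, and every other vertex has an outer neighbor. So all of $Z$ remains labeled. A new bin consists of old bins and rows. Each of these rows is matched into an old bin, which is adjacent to it and hence lies in the same new bin. Exactly one vertex is not matched inside the new bin, which gives the count in (a).

In a gain, flipping the two even paths gives another maximum matching of $\Gamma$. By (S3) it has the same bins and rows. An alternating path from an exposed vertex enters another bin only through its stem, and can then reach all of it. In particular, the two bins containing the ends of the flipped paths are not reached. Thus the reached bins and their rows form a valid state. This proves (a).

For (b), a row survives while it is adjacent to a surviving bin. An outer neighbor of $x$ lies in the bin of $x$.

Edges between gates and their heads are never pruned, so by (b) a live head has a live gate. Heads are outer throughout their lives, so every row is a gate. By (a), every bin contains one more head than gates. Hence some head in the bin has its gate outside the bin. That gate is virtual or a row, which proves (c).

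Count heads minus non-virtual gates. Over the live vertices this count is $\mathrm{ex}$. Over all vertices that ever entered it is $\mathrm{ex}+2g$. So it is $2g$ over the dead vertices. Every dead gate has a dead head, and (d) follows. □

### 3.2 Prices and Charges

Every gate $a$ has a *load*, initially zero. Its *price* is $p(a)=(1+\frac1{10b})^{\mathrm{load}(a)}$, and its *length* is $\lceil p(a)\rceil$.

A *route* begins at a virtual gate and moves to the bin of its head. It may then repeatedly take an edge of $\Gamma$ from the current bin to a row with a live head, and move to the bin of that head. The *distance* of a bin is the least total length of the gates on a route to it. A bin is *near* if its distance is at most $b$. An extension never increases distances, since a gate that becomes outer merges with the bins before and after it on a route.

To *charge* a vertex $v\in Z$, we choose an outer vertex $x$, called the *sink*, and a simple route to the bin of $x$ with total price at most $5b$. We then add one to the load of every gate on the route. The sink is $v$ itself or, in phases without pruning, a neighbor of $v$ in $\Gamma$. A vertex is charged at most once in each life.

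A charge also sends one unit of *flow* along each edge that its route uses from a bin to a row. Two conservation laws hold:

1. The flow into a non-virtual gate equals its load.
2. For every bin, the total load on the gates of its heads equals the number of charges with sink in the bin plus the flow sent from its vertices.

Before pruning, we cancel cycles of flow in the bipartite multigraph of current bins and rows. This preserves the total at each bin and each row, and leaves $O(n)$ of these edges with flow. Pruning keeps these edges, the edges of a closed forest, and the edges between gates and their heads. It leaves $O(n)$ edges and changes neither bins nor rows.

The first lemma below shows that gains waste few charges. The second shows that the bins that are not near are separated by a small cut.

**Lemma 10.** *Before the $\gamma$-th gain at most $2n$ charges are made, and any $n$ gates have total length at most $3n$.*

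*Proof.* Suppose inductively that at most $2n$ charges have been made. Each raises the sum of the prices by at most $5b/(10b)$, so the total increase is at most $n$. This gives the bound on lengths. It also shows that every price is at most $n+1$, so every load is at most $11b\ln(n+1)$.

By Lemma 9(b), all flow into dead gates comes from dead vertices. Summing the second conservation law over the dead bins gives
$$\#\{\text{charges with a dead sink}\}\le\sum_{\text{dead heads }d}\mathrm{load}(\mathrm{gate}(d))-\sum_{\text{dead gates }a}\mathrm{load}(a).$$
By Lemma 9(d), the right side is a sum of at most $2(\gamma-1)$ loads, so it is less than $n$. By Lemma 9(b), every other charge belongs to a live vertex, so there are at most $n$ of those. Thus fewer than $2n$ charges have been made, and the next charge preserves the bound. □

For a set $\mathcal O$ of bins, let $N(\mathcal O)$ be the set of rows adjacent to it in $\Gamma$.

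**Lemma 11.** *Suppose that the entrances have total length at most $3n$. Forbid routes to use some $k$ of the bins. Then there is a set $\mathcal O$ of bins, each with a permitted route of length at most $b$, such that*
$$|\mathcal O|-|N(\mathcal O)|\ge \mathrm{ex}-k-K/10 .$$
*In particular, a maximum matching of $\Gamma$ exposes at most $K/10$ vertices in bins that are not near.*

*Proof.* Measure distances using permitted routes. For an entrance $a$, let $d(a)$ be the least distance of an adjacent bin, or $0$ if $a$ is virtual. Some $r\in\{1,\dots,b\}$ satisfies $d(a)\le r<d(a)+\lceil p(a)\rceil$ for at most $3n/b\le K/10$ entrances. Let $\mathcal O$ consist of the bins at distance at most $r$.

Each permitted bin outside $\mathcal O$ has an entrance. That entrance is either one of the at most $K/10$ exceptions or a row outside $N(\mathcal O)$. Distinct bins have distinct entrances, so
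$$\#\text{rows}-|N(\mathcal O)|\ge\#\text{bins}-|\mathcal O|-k-K/10 .$$
This is the stated inequality. For the last claim take $k=0$. Bins are odd, so every matching of $\Gamma$ exposes at least $|\mathcal O|-|N(\mathcal O)|$ vertices in the bins of $\mathcal O$. □

### 3.3 Proof of Theorem 1

By Theorems 7 and 8, we have $\nu-|M|<2K$ when the algorithm reaches the value $K$. Each successful phase makes $\Omega(K/\log n)$ augmentations, so there are $O(\log n)$ phases for each $K$. After the failure at $K=1$, the matching is maximum. Every phase takes $\tilde O(n^{2/3}+n^{1/3}R)$ passes, and Theorem 5 completes the proof. □

## 4 Phases with Many Remaining Augmentations

Here $\Gamma$ is sparse and is stored in memory. Every edge $e\in E$ has an implicit weight $q_e$, initially $1$. The phase LARGEPHASE repeats the following iteration $O(n\log n/K)$ times.

1. In one pass, apply Theorem 6 with $\eta=1/2$ to the edges of $G$ that join a row to a bin and have $q_e\ge n^{-4}$. Add the edges of the sparsifier to $\Gamma$. This changes no bin or row.
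2. In a second pass, examine each edge $xy$ in both orientations. If $x$ currently lies in a near bin, act as follows.
   - If $y\notin Z$, extend by $xy$ and the pair of $y$. Charge the new head along a shortest route.
   - If $y$ lies in another bin, add $xy$, making an extension or a gain.
3. Count a *change* whenever a vertex enters $Z$, dies, or turns from a row into an outer vertex during step 2. Let $c$ be the number of changes and $X$ the set of changed vertices. By Lemma 9(a), at most $2c$ of the bins present before step 2 merge or die. Forbid these bins, and apply Lemma 11 to the state before step 2 with the lengths after step 2. This gives a set $\mathcal O$.
4. Multiply each $q_e$ by $2^{-\chi(e)}$, where
$$\chi(e)=\#\{\text{ends of }e\text{ in }N(\mathcal O)\cup X\}-\#\{\text{bins of }\mathcal O\text{ containing exactly one end of }e\}.$$
5. Prune $\Gamma$.

**Lemma 12.** *An iteration increases $\sum_e q_e$ by at most $n^{-2}$.*

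*Proof.* The bins of $\mathcal O$ have routes through unchanged bins, and lengths only grow. So they are near throughout step 2. Suppose $\chi(xy)<0$, with $x$ in a bin of $\mathcal O$. Then $y\notin N(\mathcal O)\cup X$. If $y$ were outside $Z$ or in another bin, step 2 would have changed $y$ or the bin of $x$. Thus $y$ is a row outside $N(\mathcal O)$, and $\chi(xy)=-1$.

Among the edges sparsified in step 1, let $A$ be the weight from $\mathcal O$ to rows outside $N(\mathcal O)$. Let $B$ be the weight from $N(\mathcal O)$ to bins outside $\mathcal O$. The latter edges have $\chi\ge1$.

The cut around $\mathcal O\cup N(\mathcal O)$ has weight $A+B$. The quantity $B-A$ is the weighted degree of $N(\mathcal O)$ minus that of $\mathcal O$. The sparsifier preserves degrees and has no edge of the first kind, so its cut has weight exactly $B-A$. Hence $B-A\ge(A+B)/2$, that is, $A\le B/3$.

These edges therefore change the total weight by at most $A-B/2\le0$. The edges lighter than $n^{-4}$ add at most $n^{-2}$. □

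### Proof of Theorem 7

Suppose that the phase completes $T=O(n\log n/K)$ iterations and still $\nu-|M|\ge K$. Let $M^*$ be a maximum matching, and let $\mathrm{ex}^*\le\mathrm{ex}-2K$ be the number of vertices it exposes. All but at most $\mathrm{ex}^*$ bins of $\mathcal O$ are left by an edge of $M^*$. So in each iteration
$$\sum_{e\in M^*}\chi(e)\le|N(\mathcal O)|+c-|\mathcal O|+\mathrm{ex}^*\le 3c-K .$$
Every pair that enters is charged. By Lemma 10 there are therefore $O(n)$ lives, and $O(n)$ changes in the whole phase.

By Lemma 12, every $q_e$ stays below $n^2$. So the values $\chi(e)$ of an edge sum to at least $-2\log_2 n$ over all iterations. Hence $-n\log_2 n\le O(n)-TK$, which is false for a large enough constant in $T$.

It remains to represent the weights. For every vertex we count the iterations in which it lay in $N(\mathcal O)\cup X$. The $O(n)$ bins that ever exist form a laminar family on the lives. We store this family, and count for each bin the iterations in which it belonged to $\mathcal O$. These $O(n)$ counters determine every $q_e$. □

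## 5 Two Search Procedures

The procedure CLOSE finds all blossoms among vertices that are already labeled. The procedure EXPLORE labels new vertices.

**Theorem 13** (CLOSE). *Given a search forest that labels a set $Z$, in $\tilde O(R)$ passes we can find an augmenting path in $G[Z]$ or extend the forest to one that is closed in $G[Z]$.*

**Theorem 14** (EXPLORE). *Let $U$ be an induced subgraph of $G$ that is perfectly matched by $M$. Add an exposed vertex $s$ adjacent to a given set of vertices of $U$. In $\tilde O(L)$ passes we can find a search forest of $U+s$ that labels exactly $\beta$ pairs, or labels fewer and is closed.*

Both procedures use $\tilde O(n)$ space and succeed with high probability.

**Roadmap:** Section 5.1 proves Theorem 13. Section 5.2 closes forests on small sets, and Section 5.3 constructs the small sets. Section 5.4 combines these to prove Theorem 14.

### 5.1 Proof of Theorem 13

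In a digraph whose nodes are all reachable from $s$, a node $c$ *dominates* $v$ if every path from $s$ to $v$ contains $c$. We write $\mathrm{idom}(v)$ for the parent of $v$ in the dominator tree. Sparse subgraphs that preserve dominators are known to exist [11]. We need to find one in few passes.

**Lemma 15.** *A subgraph with $O(n\log n)$ arcs and the same dominators can be found with $O(\log n)$ shortest path computations.*

*Proof.* Store a spanning out-tree, and decompose it into heavy paths. Consider a heavy path $p_1,\dots,p_k$, and let $T$ be the subtree rooted at $p_1$. Let $p_0$ represent all nodes outside $T$. A *$j$-path* starts at $p_j$ and has all its internal nodes in $T$ but off the heavy path.

For each $v\in T$, store a $j$-path to $v$ for the least possible $j$, and one for the greatest possible $j$. Each family is a shortest path forest: split every $p_j$ into a source and a sink, and give the sources large offsets that increase or decrease with $j$. Heavy paths of equal light depth have disjoint subtrees and are handled together.

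Now delete $c=p_i$. The nodes outside $T$, and the nodes $p_j$ with $j<i$, remain reachable in the tree. Let $v\in T$ be reachable in the full digraph without $c$. A path to $v$ ends with a $j$-path for some $j\ne i$. By induction along this path, $p_j$ is reachable in the stored subgraph without $c$. If $j<i$, use the stored path of least index. If $j>i$, follow the heavy path from $p_j$ and use the stored path of greatest index. Either way we reach $v$ without $c$. □

By Lemma 4, it suffices to implement one thorough round. Form a digraph on the current blossoms and a source $s$. It has an arc from $s$ to each root, and an arc $X\to Y$ whenever a vertex of $X\ne Y$ is adjacent to the stem of $Y$. Store the edges given by Lemma 15, and compute the dominator tree. Also store a spanning forest $F$ of the edges between distinct blossoms. Below, "node" always refers to a blossom at the start of the round.

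Suppose that we process these edges, possibly with others, and find no augmenting path. Let $B$ be a resulting blossom, and let $c$ be its topmost node in the search forest. Then:

$(*)$ The node $c$ dominates each node $X$ of $B$. Moreover, $B$ contains every dominator of $X$ strictly below $c$, together with its stem.

Indeed, each node of $B$ other than $c$ now has an outer stem, so every stored arc into it comes from $B$. This proves the first statement for the stored digraph, and hence for the full one. The second holds because $B$ contains the tree path from $c$ to $X$.

If the ends of an edge of $F$ have no common dominator except $s$, then by $(*)$ processing finds an augmenting path. Otherwise let $S$ be the least set of nodes satisfying two rules.

1. For each edge $XY$ of $F$, the set $S$ contains the dominator tree paths from $X$ and $Y$ up to, but excluding, their lowest common ancestor.
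2. For each arc $X\to Y$ with $Y\in S$, the set $S$ contains the dominator tree path from $X$ up to, but excluding, $\mathrm{idom}(Y)$.

Neither $s$ nor a child of $s$ belongs to $S$.

We compute $S$ by one reachability computation. With $O(n\log n)$ auxiliary nodes for vertical paths whose lengths are powers of two, any vertical path can be represented by two arcs. Decompose the dominator tree into heavy paths. Split the path in rule 2 into its part on the heavy path of $\mathrm{idom}(Y)$ and the remainder. For a fixed $Y$ the first parts are nested, and one pass finds the longest. The remainder is one of $O(\log n)$ paths determined by the end $x\in X$ of the edge. We create a node for each of these, and the edge generates one arc from $Y$ to such a node. We store the $O(n\log n)$ edges used to derive $S$, and then process all stored edges.

We check that this round is thorough. Define the *class* of a node to be its lowest dominator outside $S$, which may be the node itself. Give the same class to its vertices and, if the node is in $S$, to its stem. By the two rules, if one end of an edge was initially outer and the other end has a class, then the two classes are equal. This applies in particular to the edge from the stem of a node of $S$ to its parent. So the tree path from any node to the node naming its class stays inside that class.

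It follows that every step is a shrinking step within one class, and that only stems of nodes in $S$ become outer. Conversely, $(*)$ and induction on the derivation of $S$ show that all these stems become outer. Each class is therefore a single blossom, and no edge with an initially outer end is violated. □

### 5.2 Closing Forests on Small Sets

**Lemma 16.** *Consider sets of $O(\beta)$ vertices each, of total size $\tilde O(n)$, each with its own single-root search forest. Every forest can be closed in the graph induced by its set in $\tilde O(1+N/L)$ passes in total. Here $N$ counts the vertices that become outer, summed over the sets. If we stop early, the bound holds with $N$ counted up to the start of the last round.*

*Proof.* Each set has a parameter $\tau$, initially $1$. In a round we store two lists for each vertex of the set. One has up to $2\tau+2$ edges to unlabeled vertices. The other has up to $2\tau+2$ edges to distinct blossoms. We then process the lists.

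If a vertex with a full list is outer at the end of the round, then at least $\tau$ vertices became outer. Suppose that fewer did, and that an edge $xy$ is violated with $x$ outer. The lists of $x$ are complete, so $y$ was neither unlabeled nor outer at the start. Thus $y$ was inner and is now outer. By symmetry $x$ was inner too, so the round is thorough.

After a round with at least $\tau$ new outer vertices, replace $\tau$ by $\min(2\tau,L)$. By Lemma 4, a set is finished after $\lambda$ consecutive rounds of the other kind.

We run the sets in lockstep, which takes $\tilde O(1+N/L)$ rounds. The rounds with $\tau=1$ store $\tilde O(n)$ edges in total. Every other round stores $O(\beta\tau)=O(n)$ edges for its set. It follows, within $\lambda$ rounds, a round in which that set had at least $\tau/2$ new outer vertices. So $\tilde O(n+\beta N)$ edges are stored overall. Fetching $O(n)$ of them per pass gives the bound. □

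### 5.3 Balls and Blocks

In a graph perfectly matched by $M$, consider alternating paths that begin and end with pairs. Let $\delta(v,u)$ be the least number of non-matching edges on such a path from $v$ to $u$. The *ball* $B(v,r)$ is the union of those paths from $v$ that have at most $r$ non-matching edges. Let $\rho=2L\lambda$.

**Lemma 17.** *For $r\le\rho$, the ball $B(v,r)$ can be computed in $r$ passes and $\tilde O(|B(v,r)|)$ space, using a seed of $\tilde O(\rho)$ bits shared by all $v$. In $\rho$ passes and $\tilde O(n)$ space, we can also accept a set of vertices that includes every $v$ with $|B(v,\rho)|\le2\beta$ and no $v$ with $|B(v,\rho)|>64\beta$.*

*Proof.* We use the inverse Tutte matrix [17] over a prime field of sufficiently large polynomial size. Let $T=T_0+tT_1$ be skew-symmetric, where $T_0$ has entries $\pm1$ on the pairs and $T_1$ is supported on the other edges. For $u\ne v$,
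$$(T^{-1})_{uv}=\pm\,\mathrm{Pf}(T\text{ without }u,v)/\mathrm{Pf}(T),$$
and the denominator has constant term $\pm1$. A perfect matching of the graph without $u$ and $v$ needs at least $\delta(v,u)$ edges outside $M$, and this number suffices. So the entry vanishes to order at least $\delta(v,u)$ in $t$.

Following [18], give an edge $e$ the entry $\sum_{i\le\rho}z_i\Lambda_e(y_i)$. Here the $y_i$ and $z_i$ are random, and the $\Lambda_e$ are the Lagrange polynomials of the at most $n^2$ edge names. Some choice of the $y_i$ and $z_i$ keeps exactly the non-matching edges of a given shortest path. So if $\delta(v,u)\le\rho$, the coefficient of $t^{\delta(v,u)}$ is a nonzero polynomial of degree at most $\rho n^2$ in the seed. By the Schwartz–Zippel lemma, its value is nonzero with high probability.

The coefficient vectors of column $v$ satisfy $x_0=T_0^{-1}e_v$ and $x_{j+1}=-T_0^{-1}T_1x_j$. Each product takes one pass and touches only $B(v,j+1)$. The pairs that meet the supports of $x_0,\dots,x_r$ form $B(v,r)$.

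Applying the recurrence to a random combination of the columns in a set $Q$ tells every $v$ whether $\delta(v,u)\le\rho$ for some $u\in Q$. Sample $Q$ at rate $1/(16\beta)$. The answer is positive with probability at most $1/8$ if $|B(v,\rho)|\le2\beta$, and at least $3/4$ if $|B(v,\rho)|>64\beta$. We run $O(\log n)$ trials in parallel and accept $v$ if most answers are negative. □

The next lemma takes the place of transitivity.

**Lemma 18.** *Let $P$ be an alternating path consisting of at most $L$ pairs. If a pair $e$ of $P$ lies in $B(z,r)$, then the part of $P$ from $e$ to one of its two ends lies in $B(z,r+L)$.*

*Proof.* Take the union of $M$, $P$, and the path from $z$ to $e$. It has at most $r+L$ non-matching edges. Attach an exposed root to $z$ and take a closed forest. This forest labels $e$, and its labeled pairs lie in $B(z,r+L)$. By Lemma 2, $P$ has at most one gap. □

A *sweep* first accepts vertices as in Lemma 17. It then runs the following *batches*, for $i=0,\dots,\lambda-1$, with $r_i=2L(\lambda-1-i)$.

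1. Make each remaining accepted vertex a center with probability $\min(1,2^i/n)$.
2. For each center $z$, record the *block* $B(z,r_i+L)$, computed in the current graph.
3. Remove all the balls $B(z,r_i)$ from the current graph.

The last batch removes every remaining accepted vertex. We run two sweeps, the second on the graph left by the first.

**Lemma 19.** *The two sweeps take $\tilde O(L)$ passes and $\tilde O(n)$ space. Each block has $O(\beta)$ vertices, and each vertex lies in $O(\log n)$ blocks of each batch. Moreover, any alternating path of at most $\beta$ pairs, all of them removed, splits into $O(L\log n)$ pieces. Each piece lies in one block, and meets $O(\log n)$ blocks of that block's batch.*

*Proof.* The size bound holds because centers are accepted. Let $i\ge1$. A vertex that survives batch $i-1$ lies in $B(z,r_{i-1})$ for only $O(n\log n/2^i)$ accepted vertices $z$, since otherwise one of them would have been chosen. As $r_{i-1}=r_i+2L$, it lies in $B(z,r_i+2L)$ for $O(\log n)$ centers of batch $i$. For $i=0$ this follows directly from the sampling rate. So all balls of a batch can be computed together in $\tilde O(n)$ space.

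Cut the path into at most $L$ stretches of at most $L$ pairs. For each stretch, maintain a subpath $P$ that contains no removed pair, initially the whole stretch. By Lemma 18, a pair of $P$ removed in the current batch lies in a prefix or suffix of $P$ that is contained in a block. Cut off the longest such prefix and suffix as pieces. What remains contains no removed pair, and at the end nothing remains. Each stretch thus yields $O(\log n)$ pieces.

Finally, if a block with center $z$ meets $P$, then by Lemma 18 the ball $B(z,r_i+2L)$ contains an end of $P$. There are $O(\log n)$ such centers. □

### 5.4 Proof of Theorem 14

EXPLORE maintains a *main forest* of $U+s$, which starts as the root $s$.

1. Run the two sweeps on a copy of $U$.
2. Repeat the following trial $O(L\log^3 n)$ times. Choose a random batch, and keep each of its blocks independently with probability $1/\lambda$. Then repeat (a) and (b) $\lambda$ times.
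   - (a) Close the main forest in the graph induced by its labeled vertices.
   - (b) For each kept block, take its unlabeled vertices and a new root adjacent to those that have an outer neighbor. Find a closed forest of this graph. Replace its root edges by edges to the outer neighbors, and process its edges in the main forest.
3. Perform (a) once more. Then make $1+2w$ plain passes, where $w=2\rho+3$.

By (S2) and Lemma 2, step (b) adds to the main forest exactly the pairs labeled in the blocks. As soon as $\beta$ distinct pairs have been labeled in the main and block forests together, we stop and transfer them. We return the main forest as it stood when it had exactly $\beta$ pairs.

Steps (a) and (b) use Lemma 16. Each vertex lies in $\tilde O(1)$ blocks, so the values of $N$ sum to $\tilde O(\beta)$. The total is $\tilde O(L+\beta/L)=\tilde O(L)$ passes.

Assume from now on that fewer than $\beta$ pairs are ever labeled. We must show that the final forest is closed.

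**Claim A.** *Fix, before step 2, an alternating path from $s$ with at most $\beta$ pairs, all removed by the sweeps. With high probability, step 2 labels all of it.*

Consider its first piece that is not fully labeled. With probability $\Omega(1/\log^2 n)$, a trial keeps the block of this piece and no other block that meets the piece. Suppose this happens.

After (a), every violated edge has an unlabeled end. By Lemma 2, the first gap of the piece has an end adjacent to an outer vertex, and so does at least one of any two consecutive gaps. Step (b) labels these gaps entirely. By Lemma 2 applied to the closed forest of the block, no other gap is split in two. So the number of gaps falls from $g$ to at most $\lfloor g/2\rfloor$, and the trial labels the whole piece. There are $O(L\log n)$ pieces, so a Chernoff bound proves the claim.

**Claim B.** *Every pair labeled by the end of the first plain pass was removed by the sweeps.*

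Call the vertices of these pairs *early*. Divide the remaining plain passes into two windows of $w$ passes. A path in a ball of radius $\rho$ has fewer than $w$ vertices. By Lemma 3, each window has a moment at which this path has no violated edge.

Let $c$ be an early vertex that is still inner at the end of the first window. It is inner throughout that window. By Lemma 2, every path of $B(c,\rho)$ becomes labeled. Hence $|B(c,\rho)|\le2\beta$, and the first sweep removed $c$.

Now suppose that an early pair $e$ survived the first sweep, and let $v$ be an end of $e$. Take any path of $B(v,\rho)$ in the graph left by that sweep. Consider a moment of the second window at which this path has no violated edge. Every early vertex that is inner at this moment was removed. So $e$ lies inside a blossom. By (S1), the stem of this blossom, if it has one, is early, and so it was removed. The path therefore avoids the stem, and it is labeled by Lemma 2. Thus this ball has at most $2\beta$ vertices, and the second sweep removed $e$. This proves the claim.

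For each pair reachable from $s$ by an alternating path, fix one such path. Take its longest prefix that consists of at most $\beta$ pairs, all of them removed. By Claim A this prefix is labeled in step 2, so it has fewer than $\beta$ pairs. Suppose that the path has a next pair. By Lemma 2, that pair is labeled by the end of the first plain pass. By Claim B it was removed, which contradicts the choice of the prefix.

Hence step 2 labels every reachable pair, and the forest is closed in step 3. □

## 6 Phases with Few Remaining Augmentations

Let $K\le n^{1/3}$. The phase SMALLPHASE first makes $M$ maximal in one pass. It then keeps $\Gamma=G[Z]$ and never prunes. We store only a closed forest, the heads and gates, the loads, and the set of charged vertices. Vertices outside $Z$ count as uncharged.

Suppose that further steps on the stored forest label new pairs, giving sets $Z=Z_0\subset Z_1\subset\dots\subset Z_r$. We *absorb* these pairs as follows. If CLOSE finds no augmenting path in $G[Z_r]$, we extend the state by the pairs in order. Otherwise we find, by binary search, the first $j$ for which $G[Z_j]$ has an augmenting path. We extend to $Z_{j-1}$ and make a gain with the $j$-th pair. One reachability computation on the bins and rows then gives the survivors and, with (S2), their forest. Absorbing takes $\tilde O(R)$ passes.

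Let $\ell=\lceil n^{2/3}/K\rceil$. The phase consists of $O(K\log n)$ *epochs*. An epoch ends at once if it makes a gain.

1. On a copy of the forest, make $\ell$ plain passes in $G$. If they find an augmenting path, or turn at least $b$ charged rows outer, absorb all the labeled pairs and end the epoch. Otherwise choose $t\in\{1,\dots,\ell\}$ uniformly, and absorb the pairs labeled in the first $t$ passes.
2. Call a vertex *new* if it enters $Z$ in this step. Repeat the following iteration $O(\lambda b/\beta)$ times, stopping once there are $b$ new vertices.
   - (a) Compute the distances. A bin is a *source* if it is near or contains a new vertex.
   - (b) Run EXPLORE on $G-Z$, with $s$ adjacent to the neighbors of the source bins.
   - (c) Replace the edges at $s$ by edges to source bins. Process the edges found, and absorb the pairs they label.
3. A vertex of $Z$ is *eligible* if it is uncharged and lies in, or is adjacent to, a bin at distance at most $2b$. If there are at least $b$ eligible vertices, charge $b$ of them along one shortest path tree.

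The charges in step 3 are allowed, because $b$ charges multiply each price by at most $e^{1/10}$. An epoch takes $\tilde O(\ell+(b/\beta)(L+R))$ passes. So the phase takes $\tilde O(n^{2/3}+n^{1/3}R)$ passes, and it uses $\tilde O(n)$ space.

Call an epoch *productive* if it makes a gain, turns $b$ charged rows outer, or makes $b$ charges.

**Lemma 20.** *If $\nu-|M|\ge K$ at the start of an epoch, then the epoch is productive with probability at least $1/2$.*

### Proof of Lemma 20

Fix $K$ disjoint augmenting paths. Let $\pi_i$ be the shortest prefix of the $i$-th path that contains $h=\lceil3b/K\rceil$ uncharged vertices. If there is no such prefix, let $\pi_i$ be the whole path. We may assume that step 1 reaches the choice of $t$.

**The prefixes have few gaps.** During the $\ell$ plain passes, at most $Kh+b\le5b$ vertices of the prefixes become outer. With probability at least $1/2$, at most $10b/\ell$ of them do so in pass $t$. By Lemmas 2 and 3, at most $K+10b/\ell$ gaps then meet the prefixes. Assume that this holds, and that the epoch makes no gain. We show that step 3 finds $b$ eligible vertices.

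**New vertices are eligible.** A new gate has length $1$. It is attached to a source bin, or to an earlier new vertex that is outer. Distances do not increase in step 2. By induction, the bin of the $j$-th new head has distance at most $b+j$. There are at most $b/2+\beta\le b$ new pairs, so every new vertex is eligible. We may therefore assume that step 2 runs to its end with fewer than $b$ new vertices.

**Half of the prefixes enter $Z$.** Call an iteration *complete* if EXPLORE labels fewer than $\beta$ pairs, so that its forest is closed. Fewer than $b/\beta$ iterations are not complete. By Lemma 2, a complete iteration splits no gap, and it fills every gap that has an end adjacent to a source bin.

Call the gaps present at the start of step 2 *old*. Consider two consecutive current gaps inside one old gap. The vertices between them are new, and no edge of $G[Z]$ is violated. By Lemma 2, one of the two gaps has an end adjacent to a new outer vertex, and hence to a source bin. So a complete iteration reduces the number of gaps inside an old gap from $g$ to at most $\lceil g/2\rceil$.

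Divide the iterations into runs of $\lambda$, and consider a run in which all iterations are complete. Before its last iteration, every old gap contains at most one gap. Suppose that more than $K/2$ prefixes are not yet inside $Z$. For each of them, let $x_i$ be the vertex just before its first gap. Flipping the paths up to the vertices $x_i$ gives a maximum matching of $\Gamma$ that exposes all of them. By Lemma 11, all but $K/10$ of the $x_i$ lie in near bins. So the last iteration finishes at least $2K/5$ old gaps that meet the prefixes.

This can happen in at most $(K+10b/\ell)/(2K/5)=O(b/\beta)$ runs. With a large enough constant in step 2, at least $K/2$ prefixes therefore end up inside $Z$.

**These prefixes supply the charges.** None of them is a whole augmenting path, so each contains $h$ uncharged vertices. Fix $j\le h$. On each of these prefixes take the $j$-th uncharged vertex, or its predecessor if it is an odd number of edges from the start. Flipping the paths up to the chosen vertices exposes all of them. By Lemma 11, at least $K/2-K/10$ of them lie in near bins.

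So for each $j$, at least $2K/5$ of the $j$-th uncharged vertices are eligible. The total is at least $2Kh/5\ge b$. □

### Proof of Theorem 8

By Lemma 10, a phase makes at most $2n$ charges. A charged row turns outer at most once in its life. So the number of productive epochs is at most $\gamma+4n/b=O(K)$.

If the phase fails with $\nu-|M|\ge K$, then Lemma 20 applies to each of its $O(K\log n)$ epochs. For a large enough constant, a Chernoff bound shows that so few of them are productive only with polynomially small probability. This proves Theorem 8, and completes the proof of Theorem 1. □
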